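\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\RR{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\veps{\varepsilon}
\newcommand\Sine{\mathrm{Sine}_\beta}
\newcommand\negl{\mathrm{negl}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Fisher--Hartwig asymptotics for random Jacobi matrices]{Fisher--Hartwig asymptotics for the characteristic polynomial of random Jacobi matrices, and the G$\beta$E}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
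We compute, up to a factor $1+o(1)$, the joint moments of positive real order of the modulus of the characteristic polynomial of a random Jacobi matrix, at nonzero points of the bulk. The formula is universal, and its constant is that of the circular $\beta$ ensemble. For the G$\beta$E, with any $\beta>0$, we treat all bulk points, all exponents larger than $-1$, and exponential weights of the eigenvalue counting function.
\end{abstract}
\maketitle

\section{Introduction}
Augeri, Butez and Zeitouni \cite{ABZ} proved that the logarithm of the characteristic polynomial of a random Jacobi matrix, centered and divided by $\sqrt{\log n}$, is asymptotically Gaussian. In this paper we find the exact asymptotics of its Laplace transform, at several points and without rescaling. We first describe the model.

Let $J_n$ be the symmetric tridiagonal matrix with diagonal $b_n,\dots,b_1$ and off-diagonal $a_{n-1},\dots,a_1$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $J_n/\sqrt n$, and put $D_n(z)=\prod_i(z-\lambda_i)$.

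\begin{assumption}\label{ass}
Let $v=2/\beta>0$. The variables $a_k,b_k$, $k\ge1$, are independent, and
\[a_k^2=k+e_k+\sqrt k\,g_k,\]
where $e_k$ is deterministic, $e_k=O(1)$ and $e_{k+1}-e_k=O(1/k)$. The variables $b_k,g_k$ are centered, with variance $v+O(k^{-c_0})$ for some $c_0\in(0,1/6]$, and $\sup_k\EE(|b_k|^q+|g_k|^q)<\infty$ for every $q$.
\end{assumption}

This is weaker than the assumption of \cite{ABZ}, which also asks for densities and exponential moments. For $\Re\alpha>-1/2$ and $0<|z|<2$, set
\begin{align}
C_\beta(\alpha)&=\lim_{n\to\infty}n^{-v|\alpha|^2}\prod_{k=0}^{n-1}\frac{\Gamma(1+\beta k/2)\,\Gamma(1+\beta k/2+2\Re\alpha)}{|\Gamma(1+\beta k/2+\alpha)|^2},\label{eq-C}\\
\bar e_n(z)&=\int_0^1e_{\lceil nu\rceil}\Big(1-\frac{\mathbf 1_{u<z^2/4}}{\sqrt{1-4u/z^2}}\Big)\frac{du}{2u}.\notag
\end{align}
By Stirling's formula the limit is positive and locally uniform in $\alpha$. The sequence $\bar e_n(z)$ is bounded. Our main result is the following.

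\begin{theorem}\label{theo-main}
Let Assumption \ref{ass} hold. Fix distinct $z_1,\dots,z_p\in(-2,2)\setminus\{0\}$ and $s_1,\dots,s_p>0$. Then
\begin{multline}\label{eq-main}
\EE\prod_{j=1}^p|D_n(z_j)|^{s_j}=(1+o(1))\prod_{j<k}|z_j-z_k|^{-vs_js_k/2}\\
\times\prod_{j=1}^pC_\beta(s_j/2)\,e^{s_j(n(z_j^2/4-1/2)+\bar e_n(z_j))}\,n^{vs_j^2/4}\,(4-z_j^2)^{vs_j^2/8+(v-1)s_j/4}.
\end{multline}
The formula remains true if every $s_j$ is replaced by $\vartheta_ns_j$, for any sequence $\vartheta_n\in[(\log n)^{-1/2},1]$.
\end{theorem}

The factors $|z_j-z_k|^{-vs_js_k/2}$ express the logarithmic correlations anticipated in \cite{ABZ}. The theorem of \cite{ABZ} is contained in the case $p=1$ of the next statement.

\begin{corollary}\label{cor-clt}
In the same setting, the variables $(\log|D_n(z_j)|-n(z_j^2/4-1/2))/\sqrt{v\log n/2}$ converge jointly in law to independent standard Gaussians.
\end{corollary}

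The G$\beta$E is the case where $b_k$ is Gaussian of variance $v$ and $\beta a_k^2$ is $\chi^2$ with $\beta k$ degrees of freedom, so that $e_k=0$. By \cite{DE}, the $\lambda_i$ then have density proportional to $\prod_{i<k}|\lambda_i-\lambda_k|^\beta e^{-\beta n\sum\lambda_i^2/4}$. In this case we prove more. With $\sigma$ the semicircle law on $[-2,2]$ and $w\notin\RR$, let
\[X(w)=\sum_i\log(w-\lambda_i)-n\int\log(w-t)\,\sigma(dt),\qquad m(w)=\int\frac{\sigma(dt)}{w-t}.\]
For real $z$ we take boundary values from above. Thus, for $|z|<2$,
\[X(z)=\log|D_n(z)|-n(z^2/4-1/2)+i\pi\big(\#\{\lambda_i>z\}-n\sigma([z,2])\big).\]

\begin{theorem}\label{theo-gbe}
Consider the G$\beta$E with $\beta>0$. Fix distinct $z_1,\dots,z_p\in(-2,2)$ and put $m_j=m(z_j)$. Locally uniformly in complex $\alpha_1,\dots,\alpha_p$ with $\Re\alpha_j>-1/2$,
\[\EE\, e^{2\Re\sum_j\alpha_jX(z_j)}=(1+o(1))\,e^{G_0}\prod_{j=1}^pC_\beta(\alpha_j)\big(n(4-z_j^2)\big)^{v|\alpha_j|^2},\]
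where
\begin{align*}
G_0={}&\sum_j\Re\big[((v-1)\alpha_j-v\alpha_j^2)\log(1-m_j^2)\big]\\
&-2v\sum_{j<k}\Re\big[\alpha_j\alpha_k\log(1-m_jm_k)+\alpha_j\bar\alpha_k\log(1-m_j\bar m_k)\big].
\end{align*}
In particular, for the G$\beta$E, \eqref{eq-main} holds with $\bar e_n=0$ for all $s_j>-1$, and $z_j=0$ is allowed.
\end{theorem}

\begin{remark}[The range of exponents]
Neither range can be enlarged. For the G$\beta$E, moments of order $s\le-1$ are infinite. Under Assumption \ref{ass}, and even under that of \cite{ABZ}, all negative moments can be infinite. To see this, start from the G$\beta$E. With probability $e^{-k}$, resample $b_k$ from a symmetric density with singularities of type $1/(|u|\log^2|u|)$ at $\pm z\sqrt k$. Independently, with probability $e^{-k}$, resample $a_{k-1}^2$ from a density on $(0,1/2)$ with such a singularity at $0$. Expanding the determinant along its first row gives $\PP(|D_n(z)|<\veps)\ge c_n/\log^2(1/\veps)$ for small $\veps$.
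\end{remark}

We obtain no rate of convergence. Outside the G$\beta$E we treat neither $z=0$ nor the counting function.

\subsection{Related work}
The CLT at $z=0$ is due to Tao and Vu \cite{TV} for $\beta=1,2$. Bourgade, Mody and Pain \cite{BMP} proved a joint CLT for the real and imaginary parts of $X$ in one-cut $\beta$ ensembles. For Jacobi matrices with sub-Gaussian entries, Lambert and Paquette \cite{LP} approximated $X(z)$ by a martingale up to a tight error and deduced a joint CLT. So only the weaker hypothesis is new in Corollary \ref{cor-clt}. Augeri and Zeitouni \cite{AZ} found the first two orders of the maximum of the field.

Results with the precision of \eqref{eq-main} have relied on exact structure. For $\beta=2$, Riemann--Hilbert methods give the root singularities \cite{Kr,BWW}, and also the jumps \cite{Ch}. Kivimae \cite{Ki} related the fractional moments for $\beta=1,4$ to those for $\beta=2$. For general $\beta$, duality formulas give moments of even integer order \cite{DL,SF}. On the circle, Forrester and Frankel \cite{FF} conjectured the formula for general $\beta$, and Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} recently proved it for real exponents, with a rate. On the line, Lambert and Paquette \cite[Section 1]{LP} conjectured that the normalized moment $\EE|D_n(z)|^s$ converges, and expected the limit to agree with the circular one. Theorems \ref{theo-main} and \ref{theo-gbe} confirm both the convergence and the value of the constant, for real $s$.

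Several of our tools come from these works. Loop equations were used for fluctuations by Johansson \cite{Jo}, and Lemma \ref{lem-local} adapts the moment method of \cite{BMP} to tilted measures. The division of the recursion into three regimes is that of \cite{ABZ,LP}. Oscillating correctors, as in Lemma \ref{lem-regular}, are a standard averaging device, used for the Szeg\H{o} recursion in \cite{CMNN}. We also use the Mermin--Wagner argument and Lindeberg's replacement method.

\subsection{Notation}
We write $\|\cdot\|_q$ for the $L^q$ norm, $\lesssim$ for an inequality up to a constant independent of $n$, and $\asymp$ for a two-sided one. A quantity is \emph{negligible}, written $\negl$, if it is $O(n^{-D})$ for every $D$. We put $\delta_j=\sqrt{4-z_j^2}$. A superscript $\circ$ refers to the circular ensemble, and a superscript $\mathrm G$ to the G$\beta$E.

\section{Charges, the recursion, and the plan of the proof}

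\subsection{Charges}
A \emph{system of charges} is a finite family $(w_\ell,\alpha_\ell)$, with $w_\ell\notin\RR$, that is invariant under complex conjugation. We specify it by listing its charges in the upper half-plane. For the G$\beta$E we attach to it
\begin{align*}
V&=\log\EE\,e^{\sum_\ell\alpha_\ell X(w_\ell)},\\
G&=\frac{v-1}2\sum_\ell\alpha_\ell\log(1-m(w_\ell)^2)-\frac v2\sum_{\ell,\ell'}\alpha_\ell\alpha_{\ell'}\log(1-m(w_\ell)m(w_{\ell'})).
\end{align*}
The quantity $G$ is the value of $V$ predicted by the Gaussian approximation. Let $V_n(K)$ and $G_n(K)$ correspond to charges $\alpha_j$ at $z_j+iK/n$, and let $V_n(0)$ be the logarithm of the expectation in Theorem \ref{theo-gbe}.

The C$\beta$E consists of $n$ angles $\theta_i\in[-\pi,\pi)$ with density proportional to $\prod_{i<k}|e^{i\theta_i}-e^{i\theta_k}|^\beta$. For $\Im w\ge0$ put $X^\circ(w)=\sum_i\log(1-e^{i(w-\theta_i)})$, and extend it to $\Im w<0$ by conjugation. Define $V^\circ$ as above, and
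\[G^\circ=-v\sum_{\Im w_\ell>0>\Im w_{\ell'}}\alpha_\ell\alpha_{\ell'}\log(1-e^{i(w_\ell-w_{\ell'})}).\]
Let $V_n^\circ(\alpha,K)$ and $G_n^\circ(\alpha,K)$ correspond to one charge $\alpha$ at $iK/n$. By Morris's integral (see \cite[Proposition 4.3]{BNR}), $\exp V_n^\circ(\alpha,0)$ equals the product of Gamma functions in \eqref{eq-C}. Hence
\begin{equation}\label{eq-morris}
V_n^\circ(\alpha,0)=v|\alpha|^2\log n+\log C_\beta(\alpha)+o(1).
\end{equation}

\subsection{The recursion and its regimes}\label{sec-rec}
Let $0<|z|<2$, $x=z\sqrt n$ and $\phi_k=\det(xI_k-J_k)$, so that $\phi_n=n^{n/2}D_n(z)$. With $h_k=a_k^2-k$ and $a_0=0$,
\[\phi_{k+1}=(x-b_{k+1})\phi_k-(k+h_k)\phi_{k-1},\qquad k\ge0.\]
Here $\phi_0=1$. The value of $\phi_{-1}$ is irrelevant, and we take $\phi_{-1}=1/x$.

The \emph{turning point} is $k_*=x^2/4$. Put $\omega_k=|k-k_*|^{1/2}$. The roots of $\zeta^2-x\zeta+k$ are $\zeta_k^\pm=x/2\pm\operatorname{sign}(x)\omega_k$ in the \emph{scalar regime} $k\le k_*$, and $\zeta^\pm_k=x/2\pm i\omega_k$ in the \emph{oscillatory regime} $k>k_*$. Note that $|\zeta_k^+|\asymp\sqrt n$. Set
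\begin{gather*}
d_k=\zeta_k^+-\zeta_k^-,\qquad\rho_k=\zeta_k^-/\zeta_k^+,\qquad N_k=\prod_{i<k}|\zeta_i^+|,\\
y_k=\phi_k-\zeta_k^-\phi_{k-1},\qquad\tilde y_k=\phi_k-\zeta_k^+\phi_{k-1},\qquad\xi_k=\tilde y_k/y_k.
\end{gather*}
Then $y_0=1$ and $\xi_0=0$. In the oscillatory regime $\tilde y_k=\bar y_k$ and $|\xi_k|=|\rho_k|=1$. Since
\begin{equation}\label{eq-phi}
d_k\phi_k=\zeta_k^+y_k(1-\rho_k\xi_k),\qquad d_k\phi_{k-1}=y_k(1-\xi_k),
\end{equation}
the recursion becomes
\begin{equation}\label{eq-rec}
y_{k+1}=\zeta_k^+y_k(1+\eta_k^+),\qquad\tilde y_{k+1}=\zeta_k^+y_k(\rho_k\xi_k+\eta_k^-),
\end{equation}
where
\[\eta_k^\pm=A_k-B_k\xi_k\mp\Delta_k(1-\rho_k\xi_k),\quad A_k=-\frac{b_{k+1}+h_k/\zeta_k^+}{d_k},\quad B_k=-\frac{\rho_kb_{k+1}+h_k/\zeta_k^+}{d_k},\]
and $\Delta_k=(\zeta^-_{k+1}-\zeta_k^-)/d_k=d_k^{-2}+O(\omega_k^{-4})$ for $\omega_k\ge2$. The \emph{transition regime} will be a window of width $n^{1/3+\nu}$ around $k_*$, with $\nu$ small.

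\subsection{Plan of the proof}
We first treat the G$\beta$E as a log-gas. Above each charge $\alpha_j$ at height $K/n$ we place an opposite charge, and lower it from infinity to height $L/n$. The loop equation shows that $V-G$ changes by $O(1/L)$, provided the charges are also translated slightly along a suitable curve. The resulting neutral pairs see only the microscopic point process, which is the same on the line and on the circle. We then let $K\to0$ and use \eqref{eq-morris}.

For a general Jacobi matrix we use the recursion. Away from the turning points, the moments grow at a rate determined by the means and variances of the entries. In the transition windows we do not compute the growth. We only show that it is the same as for the G$\beta$E.

\subsection{Auxiliary propositions and proofs of the theorems}
In the first two propositions the $\alpha_j$ may depend on $n$, provided they converge. This gives the local uniformity in Theorem \ref{theo-gbe}.

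\begin{proposition}\label{prop-circle}
For every $K>0$,
\[V_n(K)-G_n(K)-\sum_j\big(V_n^\circ(\alpha_j,K\delta_j)-G_n^\circ(\alpha_j,K\delta_j)\big)\longrightarrow0.\]
\end{proposition}

\begin{proposition}\label{prop-real}
If $\Re\lim\alpha_j>-1/2$ for all $j$, then $\lim_{K\downarrow0}\limsup_n|V_n(K)-V_n(0)|=0$. The same holds for $V_n^\circ(\alpha_j,\cdot)$.
\end{proposition}

\begin{proposition}\label{prop-univ}
In the setting of Theorem \ref{theo-main}, including its last sentence,
\[\EE\prod_j|D_n(z_j)|^{s_j}=(1+o(1))\,e^{\sum_js_j\bar e_n(z_j)}\,\EE^{\mathrm G}\prod_j|D_n(z_j)|^{s_j}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theo-gbe}]
Since $1-|m(z_j+iy)|^2\sim2y/\delta_j$ as $y\downarrow0$,
\[G_n(K)=G_0-v\sum_j|\alpha_j|^2\log\frac{2K}{n\delta_j}+o(1),\qquad G_n^\circ(\alpha_j,K\delta_j)=-v|\alpha_j|^2\log\frac{2K\delta_j}n+o(1).\]
By Proposition \ref{prop-circle},
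\[V_n(K)=G_0+\sum_j\big(V_n^\circ(\alpha_j,K\delta_j)+v|\alpha_j|^2\log\delta_j^2\big)+o(1).\]
Proposition \ref{prop-real} allows us to take $K=0$ here, and \eqref{eq-morris} gives the formula. For the last assertion take $\alpha_j=s_j/2$, and use $|1-m_j^2|=\delta_j$ and $|1-m_jm_k||1-m_j\bar m_k|=|z_j-z_k|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main} and Corollary \ref{cor-clt}]
The theorem follows from Theorem \ref{theo-gbe} and Proposition \ref{prop-univ}. Taking $\vartheta_n=(\log n)^{-1/2}$ shows that the Laplace transform of the vector in the corollary converges to $e^{|t|^2/2}$ for $t\in(0,\infty)^p$. Tilt its law by one such $t$. The tilted Laplace transforms converge near $0$, so the tilted laws converge to $\mathcal N(t,I)$. Undoing the tilt gives vague, hence weak, convergence to $\mathcal N(0,I)$.
\end{proof}

\section{The log-gas -- proof of Propositions \ref{prop-circle} and \ref{prop-real}}

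\subsection{The loop equation and a local law}
Given a system of charges, let $\EE_*$ denote expectation under the law tilted by $e^{\sum\alpha_\ell X(w_\ell)}$. Put $d(w)=1/m(w)-m(w)=\sqrt{w^2-4}$ and
\[f_i(w)=\frac1{w-\lambda_i},\qquad T=\sum_if_i,\qquad S=X'=T-nm,\qquad P=S(S-nd)=T^2-nwT+n^2.\]
For a function $F$ write $F[w,w']=(F(w')-F(w))/(w-w')$. Then $T[w,w']=\sum_if_i(w)f_i(w')$.

Integrate by parts along the vector field $(f_i(w))_i$, using $2\sum_{i\ne k}f_i/(\lambda_i-\lambda_k)=T^2+T'$ and $\sum\lambda_if_i=wT-n$. For $\Phi$ bounded with bounded derivatives, this gives
\begin{equation}\label{eq-loop}
\EE_*\Big[\Big(P(w)-(v-1)T'(w)-v\sum_\ell\alpha_\ell T[w,w_\ell]\Big)\Phi\Big]=-v\,\EE_*\sum_if_i(w)\partial_i\Phi .
\end{equation}

\emph{The circle.} Let $\kappa(u)=\frac12\cot\frac u2$ and $\kappa_+=\kappa+i/2$. For $\Im w>0$ put $f_i(w)=\kappa_+(w-\theta_i)$, $f_i(\bar w)=\overline{f_i(w)}$, and
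\[T=\sum_i\kappa(w-\theta_i),\qquad S=(X^\circ)'=T+in/2,\qquad d=i,\qquad P=S(S-in).\]
Define $T[w,w']=\sum_if_i(w)f_i(w')$. The identity $(\kappa(a)-\kappa(b))\kappa(b-a)=\kappa(a)\kappa(b)+1/4$ shows that \eqref{eq-loop} holds unchanged, and that
\begin{equation}\label{eq-circ}
T[w,w']=\kappa_+(w-w')\big(S(w')-S(w)+in\mathbf 1_{\Im w'<0}\big)+iS(w)\mathbf 1_{\Im w'>0}.
\end{equation}
For $\Im u>0$ we have $|\kappa_+(u)|\le1/\Im u$, and both $|\kappa_+(u)|^2$ and $|\kappa'(u)|$ are at most $|\Im\kappa(u)|/\Im u$.

On the line, fix $c_1>0$ with $\max_j|z_j|<2-c_1$, and let $\Omega=\{\Im w>0,\ |\Re w|\le2-c_1+3\Im w\}$. On the circle, let $\Omega$ be the upper half-plane.

\begin{lemma}\label{lem-local}
Fix $K>0$. Consider a bounded number (possibly zero) of bounded charges in $\Omega$, at heights at least $K/n$. In both ensembles, for $n$ large, the tilted law satisfies
\[\|S(w)\|_q\lesssim\sqrt q/\Im w,\qquad w\in\Omega,\ q\ge1,\]
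uniformly in $w$, $q$ and the positions of the charges.
\end{lemma}

\begin{proof}
Write $y=\Im w$. Let $R=1+y$ on the line and $R=1$ on the circle. On the line, $S-nd=T-n/m$, $\Im T<0$, and $\Im(1/m)\asymp|d|\asymp R$ on $\Omega$. On the circle, $S-in=T-in/2$ and $\Im T<0$. In both cases $|S-nd|\asymp nR+|S|$ and $|T|\lesssim n/R+|S|$. Therefore
\[|P|\asymp|S|(nR+|S|),\qquad|T|^2+(nR+|S|)|T|\lesssim n^2+|P|.\]
We also have
\[|T'|+\sum_i|f_i|^2\lesssim|T|/y,\qquad\sum_i|f_i\,\partial_iP|\lesssim(nR+|S|)|T|/y^2.\]
With $T_*=\max_\ell|T(w_\ell)|$, we claim that
\[|T[w,w_\ell]|\lesssim(n+|T|+T_*)/y+|P|/n.\]
If $|\Im w_\ell|\ge y/2$, this follows from the Cauchy--Schwarz inequality. Otherwise it follows from the difference quotient, or from \eqref{eq-circ}.

Apply \eqref{eq-loop} with $\Phi=|P|^{2q-2}\bar P$, for an integer $q\ge1$, and absorb the term $|P|/n$ in the left side. H\"older's inequality shows that $\mathsf p=\|P(w)\|_{2q}$ satisfies
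\[\mathsf p^2\lesssim\mathsf p\,(n+\sqrt{\mathsf p}+\|T_*\|_{2q})/y+q(n^2+\mathsf p)/y^2.\]
Hence $\mathsf p\lesssim(\sqrt q(n+\sqrt{\mathsf p})+\|T_*\|_{2q})/y$.

First take for $w$ the charge at which $\mathsf p$ is largest. There $\|T_*\|_{2q}\lesssim n+\sqrt{\mathsf p}$ and $1/y\lesssim n$. This gives $\mathsf p\lesssim qn^2$, and so $\|T_*\|_{2q}\lesssim\sqrt q\,n$. For general $w$ we then get $\mathsf p\lesssim\sqrt q\,n/y+q/y^2$. Conclude with $|S|\lesssim|P|/n$ if $q\le(ny)^2$, and with $|S|\lesssim|P|^{1/2}$ otherwise.
\end{proof}

By Cauchy's formula, the lemma also gives $\|S'(w)\|_q\lesssim_q t^{-2}$ for $w=x+it$ with $|x|\le2-c_1$. Likewise $\|S[w,w']\|_2\lesssim t^{-2}$ when $|\Im w'|=t$ and $|\Re w'|\le 2-c_1$.

\subsection{Neutralizing the charges}
Fix $K>0$. For $\mathbf x$ near $\mathbf z=(z_j)$ and $t\ge2K/n$, let $V(\mathbf x,t)$ and $G(\mathbf x,t)$ correspond to charges $\alpha_j$ at $x_j+iK/n$ and $-\alpha_j$ at $x_j+it$.

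\begin{lemma}\label{lem-flow}
For fixed $L\ge2K$ there are points $\mathbf x^{(n)}\to\mathbf z$ such that
\[V_n(K)-G_n(K)=(V-G)(\mathbf x^{(n)},L/n)+O(1/L)+o(1),\]
where the constant in $O(1/L)$ does not depend on $L$. The same holds on the circle, with $p=1$ and $x^{(n)}=0$.
\end{lemma}

\begin{proof}
Let $w=x_j+it$. Take $\Phi=1$ in \eqref{eq-loop} and substitute $T=nm+S$. This gives
\begin{equation}\label{eq-mean}
\EE_*S(w)=\Psi(w)+\frac1{nd(w)}\EE_*\Big[S(w)^2-(v-1)S'(w)-v\sum_\ell\alpha_\ell S[w,w_\ell]\Big],
\end{equation}
where $\Psi(w)=\big((v-1)m[w,w]-v\sum_\ell\alpha_\ell m[w,w_\ell]\big)/d(w)$. From $m'=-m/d$ and
\begin{equation}\label{eq-mm}
m[w,w']=\frac{m(w)m(w')}{1-m(w)m(w')}
\end{equation}
we get $\partial_w\log(1-m(w)m(w'))=m[w,w']/d(w)$. Hence $\partial_{w_\ell}G=\alpha_\ell\Psi(w_\ell)$, while $\partial_{w_\ell}V=\alpha_\ell\EE_*S(w_\ell)$.

By Lemma \ref{lem-local}, each term in the bracket of \eqref{eq-mean} has expectation $O(t^{-2})$, except those coming from the low charges $w_k=x_k+iK/n$. For these, $\|S(w_k)\|_2\lesssim n/K$ and $1/(w-w_k)=1/(w-x_k)+O(K/(nt^2))$. Therefore
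\[\EE_*\big[\alpha_kS[w,w_k]+\bar\alpha_kS[w,\bar w_k]\big]=\frac{2\Re(\alpha_k\EE_*S(w_k))}{w-x_k}+O(t^{-2})=\frac{\partial_{x_k}V}{w-x_k}+O(t^{-2}).\]
In the last step we used that the high charge contributes $O(1/t)$ to $\partial_{x_k}V$. Now
\[\partial_t(V-G)=\sum_j2\Re\big[-i\alpha_j(\EE_*S-\Psi)(x_j+it)\big],\]
so we obtain the transport equation
\[\partial_t(V-G)=\sum_kc_k\,\partial_{x_k}V+O\Big(\frac1{nt^2}\Big),\qquad c_k(\mathbf x,t)=\frac{2v}n\sum_j\Re\frac{i\alpha_j}{d(x_j+it)(x_j+it-x_k)}.\]

Since $|c_k|\lesssim1/(nt(1+t))$, the system $\dot x_k=-c_k(\mathbf x,t)$ has a solution on $[L/n,\infty)$ with $\mathbf x(\infty)=\mathbf z$. It stays within $O(\log n/n)$ of $\mathbf z$. Along it,
\[\frac{\mathrm d}{\mathrm dt}(V-G)=\sum_kc_k\,\partial_{x_k}G+O\Big(\frac1{nt^2}\Big).\]
We claim that $|\partial_{x_k}G|\lesssim1$. The factor $1-m(w_\ell)m(w_{\ell'})$ can be small only if $w_\ell$ and $w_{\ell'}$ are close to the real axis, on opposite sides of it, and have the same real part. In that case \eqref{eq-mm} writes it as $w_{\ell'}-w_\ell$, which does not depend on $\mathbf x$, times a function with bounded logarithmic derivative. This proves the claim.

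Thus $V-G$ changes by $O(\log n/n)+O(1/L)$ along the curve. As $t\to\infty$ with $n$ fixed, it tends to $V_n(K)-G_n(K)$ by dominated convergence. Take $\mathbf x^{(n)}=\mathbf x(L/n)$.

On the circle, insert \eqref{eq-circ} in \eqref{eq-loop}. The terms $iS(w)$ cancel, because the charges in the upper half-plane sum to zero. The terms $in\kappa_+$ produce $\Psi(w)=-v\sum_{\Im w_\ell<0}\alpha_\ell\kappa_+(w-w_\ell)$, which is the derivative of $G^\circ$ in the same sense as above. The other terms are estimated as before, with $\kappa_+(w-x_k)$ in place of $1/(w-x_k)$. By rotation invariance $\partial_xV^\circ=0$. Hence $\partial_t(V^\circ-G^\circ)=O(1/(nt^2))$, and no translation is needed.
\end{proof}

\subsection{The microscopic limit}
We use three known facts about the stationary process $\Sine$ of intensity $1/(2\pi)$, valid for all $\beta>0$.
\begin{itemize}
\item For the G$\beta$E and any $x_j^{(n)}\to z_j\in(-2,2)$, the point process $\mathcal X_j=\{n\delta_j(\lambda_i-x_j^{(n)})\}_i$ converges in law to $\Sine$ \cite{VV}.
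\item For the C$\beta$E, $\{n\theta_i\}_i$ converges in law to the same process \cite{KS,Na}.
\item $\Sine$ is ergodic under translations. This follows from its tail triviality \cite[Theorem 1.1]{AS}; see also \cite[Section 4]{Go}.
\end{itemize}
In this subsection there is no tilt.

\begin{lemma}\label{lem-indep}
The processes $\mathcal X_1,\dots,\mathcal X_p$ converge jointly to independent copies of $\Sine$.
\end{lemma}

\begin{proof}
For real $\psi_j\in C_c^\infty(\RR)$ let $F_j^u=\exp(i\sum_{\chi\in\mathcal X_j}\psi_j(\chi+u))$, and let $F^u=F_1^u\prod_{j\ge2}F_j^0$. We first show that $\partial_u\EE F^u\to0$, locally uniformly in $u$.

Fix an integer $N$. Let $y_l=2^l/\sqrt n$, $w_l=x_1^{(n)}+iy_l$, and
\[h(\lambda)=\frac1N\sum_{l=1}^N\Re\frac{iy_l}{w_l-\lambda}.\]
Within distance $O(1/n)$ of $x_j^{(n)}$ we have $h=\mathbf 1_{j=1}+O_N(1/n)$. By Lemma \ref{lem-local}, such neighborhoods contain $O(1)$ points on average. Hence
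\[\EE\sum_ih(\lambda_i)\partial_iF^u=n\delta_1\,\partial_u\EE F^u+O_N(1).\]
Apply \eqref{eq-loop} to $\Re F^u$ and $\Im F^u$. Since $y_l(P-(v-1)T')(w_l)/n=-i\delta_1y_lS(w_l)+o(1)$ in $L^1$, we get
\[|\partial_u\EE F^u|\lesssim\Big\|\frac1N\sum_ly_lS(w_l)\Big\|_2+o(1).\]
To bound this norm, use \eqref{eq-loop} at $w=w_l$ with $\Phi=S(\bar w_{l'})$. Its right side involves $\sum_if_i(w_l)f_i(\bar w_{l'})^2$. This is a derivative of the difference quotient $T[w_l,\bar w_{l'}]$, so it is $O(n/(y_l+y_{l'})^2)$ in $L^1$. Bounding the terms $S^2$ and $T'$ by Lemma \ref{lem-local}, we find
\[y_ly_{l'}\big|\EE\,S(w_l)\overline{S(w_{l'})}\big|\lesssim\frac{y_ly_{l'}}{(y_l+y_{l'})^2}+o(1)\le2^{-|l-l'|}+o(1).\]
Thus $\limsup_n|\partial_u\EE F^u|\lesssim N^{-1/2}$, and $N$ is arbitrary.

It follows that $\EE F^0=\EE\big[U^{-1}\int_0^UF_1^u\,du\cdot\prod_{j\ge2}F_j^0\big]+o(1)$ for each fixed $U$. The average over $u$ is a bounded continuous functional of $\mathcal X_1$. By ergodicity, its $L^1$ distance to $\lim_n\EE F_1^0$ tends to $0$ as $n\to\infty$ and then $U\to\infty$. Hence $\EE F^0-\EE F_1^0\,\EE\prod_{j\ge2}F_j^0\to0$, and we conclude by induction on $p$.
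\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-circle}]
Take $\mathbf x=\mathbf x^{(n)}$ from Lemma \ref{lem-flow}, and let
\[\Xi_j=X(x_j+iK/n)-X(x_j+iL/n)=-i\int_{K\delta_j}^{L\delta_j}\mathcal S_j(u)\,du,\qquad\mathcal S_j(u)=\frac1{n\delta_j}S\Big(x_j+\frac{iu}{n\delta_j}\Big).\]
For fixed $A>L\delta_j$,
\[\mathcal S_j(u)=\sum_{\chi\in\mathcal X_j}\Big(\frac1{iu-\chi}-\frac1{iA-\chi}\Big)+\mathcal S_j(A)+o(1).\]
By Lemma \ref{lem-local}, $\|\mathcal S_j(A)\|_2\lesssim1/A$. For $B>A$, the points with $|\chi|>B$ contribute at most a constant times $A\sum_{|\chi|>B}\chi^{-2}\lesssim(A/B)(1+|\mathcal S_j(B)|)$, which is $O(A/B)$ in $L^1$.

So $\Xi_j$ is approximated in $L^1$, uniformly for large $n$, by linear statistics of $\mathcal X_j$ with compactly supported continuous test functions. These functions depend only on $K\delta_j$, $L\delta_j$ and the cutoffs $A,B$. Because $\kappa(u)-1/u$ is analytic near $[-\pi,\pi]$, the same statistics of $\{n\theta_i\}$ approximate
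\[\Xi_j^\circ=X^\circ(iK\delta_j/n)-X^\circ(iL\delta_j/n).\]
By Lemma \ref{lem-indep}, the $\Xi_j$ converge jointly to independent variables, and $\Xi_j$ has the same limit law as $\Xi_j^\circ$. All these variables are uniformly sub-Gaussian by Lemma \ref{lem-local}. Therefore
\[V(\mathbf x^{(n)},L/n)-\sum_j\log\EE\,e^{2\Re\alpha_j\Xi_j^\circ}\longrightarrow0.\]

By neutrality, the nonsingular terms of $G$ cancel in the limit, and
\[G(\mathbf x^{(n)},L/n)=-v\sum_j|\alpha_j|^2\log\frac{4KL}{(K+L)^2}+o(1).\]
The $j$th term is also the limit of $G^\circ$ for the pair of charges $\pm\alpha_j$ at heights $K\delta_j/n$ and $L\delta_j/n$. Apply Lemma \ref{lem-flow} on the line, and on the circle with these heights. The expression in the proposition is then $O(1/L)+o(1)$. Let $L\to\infty$.
\end{proof}

\subsection{Reaching the real axis}
\begin{proof}[Proof of Proposition \ref{prop-real}]
Tilt by the charges $\alpha_j$ at $z_j+i/n$. For $0\le K\le1$ we have $e^{V_n(K)-V_n(1)}=\EE_*R_K$, where
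\[R_K=\exp\Big(2\Re\sum_j\alpha_j\big(X(z_j+iK/n)-X(z_j+i/n)\big)\Big).\]
Let $M=1+\max_j|T(z_j+i/n)|/n$. By Lemma \ref{lem-local}, $\PP_*(M\ge t)\le Ce^{-ct^2}$. Put $u_i^j=n(\lambda_i-z_j)$. Taking real and imaginary parts of $T(z_j+i/n)$, we get
\begin{equation}\label{eq-M}
\#\{i:|u_i^j|\le2\}+\sum_{|u_i^j|>2}(u_i^j)^{-2}+\Big|\sum_{|u_i^j|>2}(u_i^j)^{-1}\Big|\lesssim M.
\end{equation}
Consequently
\[X(z_j+iK/n)-X(z_j+i/n)=\sum_{|u_i^j|<1}\log|iK-u_i^j|+O(M).\]
Choose $\veps>0$ and $\gamma\in(0,1)$ with $\gamma\ge-2(1+\veps)\Re\alpha_j$ for all $j$. Then $R_K^{1+\veps}\le e^{CM}\Pi$, where $\Pi=\prod_j\prod_{|u_i^j|<1}|u_i^j|^{-\gamma}$. We claim that
\begin{equation}\label{eq-UI}
\sup_n\EE_*[e^{CM}\Pi]<\infty\quad\text{for every }C.
\end{equation}

Fix $N\ge1$ and work on $\mathcal A_N=\{N\le M<N+1\}$. Let $t=1/(2N)$. Let $\varphi$ be the homeomorphism of $\RR$ that acts in each window $|u^j|<1$ by
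\[u\mapsto(1-t)u+t\operatorname{sign}(u)|u|^{1-\gamma},\]
and is the identity elsewhere. Apply it to all particles. It moves $O(N)$ of them, each by at most $t$ in the $u$ scale. Hence it changes $M$ by $O(1)$. In the windows $\varphi'\ge t(1-\gamma)|u|^{-\gamma}$, so $\Pi\le(CN)^{CN}\prod_i\varphi'(\lambda_i)$.

We next check that the logarithm of the tilted density decreases by at most $O(N)$.
\begin{itemize}
\item The Gaussian weight and the charges contribute $O(t)$ for each moved particle.
\item Since $\varphi'\ge1-t$, each of the $O(N^2)$ pairs lying in a common interval $|u^j|\le2$ loses at most $O(t)$.
\item Suppose a particle of window $j$ moves by $\mathsf d$, with $|\mathsf d|\le t$. Its interaction with a particle at $u=u_k^j$, $|u|>2$, changes by $-\beta\mathsf d/u+O(t/u^2)$, plus $O(t/n)$ if that particle lies in another window. By \eqref{eq-M}, the sum over $k$ is $O(tN)$ for each moved particle.
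\end{itemize}
Changing variables, we obtain
\[\EE_*[\Pi;\mathcal A_N]\le(CN)^{CN}\PP_*(M\ge N-C)\le(CN)^{CN}e^{-cN^2}.\]
This proves \eqref{eq-UI}.

By \eqref{eq-UI} the $R_K$ are uniformly integrable, and $\PP_*(\min_{i,j}|u_i^j|<r)\lesssim r^\gamma$ for $r<1$. In particular $\log R_K$ is tight, so $\EE_*R_K$ is bounded below. When $\min|u_i^j|\ge r$, \eqref{eq-M} gives $|\log(R_K/R_0)|\lesssim KM/r$. Hence $\EE_*|R_K-R_0|\to0$ as $K\to0$, uniformly in $n$. This is the proposition.

On the circle take $u_i=n\theta_i$. The kernel $1/u$ becomes $\kappa(u/n)/n$, which differs from it by $O(1/n)$. Each sum over the particles therefore changes by $O(1)$, and the proof is the same.
\end{proof}

\section{The three regimes -- proof of Proposition \ref{prop-univ}}
We write the exponents as $s_j=\vartheta_ns_j^0$, with $s_j^0>0$ fixed. A superscript $j$ indicates that a quantity from Section \ref{sec-rec} is evaluated at $z_j$. We write $\EE_k$ for conditional expectation given $(b_{i+1},a_i)_{i<k}$.

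Fix a small $\nu>0$, to be chosen at the end, and let $\veps=\nu/100$. The \emph{window} of $z_j$ is $[k_-^j,k_+^j)$, where $k^j_\pm=\lfloor k_*^j\pm n^{1/3+\nu}\rfloor$. The points $z$ and $-z$ have the same window. Distinct windows are at distance of order $n$. A step $k$ is \emph{regular} if it lies in no window.

\subsection{A priori bounds}
Let $\hat\omega_k=\max(\omega_k,n^{1/6})$ and $Y_k=N_k^{-1}(\phi_k-x\phi_{k-1}/2,\ \hat\omega_k\phi_{k-1})^T$. Then $|y_k|/N_k\lesssim|Y_k|$, and $|y_k|/N_k=|Y_k|$ for $k\ge k_+$. We have $Y_{k+1}=M_kY_k$, with the independent matrices
\[M_k=\frac1{|\zeta_k^+|}\begin{pmatrix}1&0\\0&\hat\omega_{k+1}/\hat\omega_k\end{pmatrix}\begin{pmatrix}x/2-b_{k+1}&(k_*-k-xb_{k+1}/2-h_k)/\hat\omega_k\\ \hat\omega_k&x/2\end{pmatrix}.\]
When $b_{k+1}=h_k=0$ and $\hat\omega_k=\omega_k$, the last matrix has operator norm exactly $|\zeta_k^+|$. It follows that for all $k$,
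\[\|\EE M_k\|\le1+O(\hat\omega_k^{-2}),\qquad\|M_k-\EE M_k\|_q\lesssim_q\hat\omega_k^{-1}.\]
Expanding the power gives $\EE|M_kY|^q\le(1+C_q\hat\omega_k^{-2})|Y|^q$ for even $q$ and deterministic $Y$. Therefore
\begin{equation}\label{eq-crude}
\|M_{k'-1}\cdots M_k\|_q\lesssim\begin{cases}n^{C_q}&\text{for all }0\le k<k'\le n,\\ n^{C_q\nu}&\text{if }k_-\le k<k'\le k_+,\end{cases}
\end{equation}
with $C_q$ independent of $\nu$. The same bounds hold if some of the entries are replaced by G$\beta$E entries.

By \eqref{eq-crude} and the Cauchy--Schwarz inequality, events of negligible probability contribute negligibly to the moments of $\phi_n/N_n$. We therefore condition, in both models, on $|b_k|,|g_k|\le n^\veps$ for all $k\le n$. This preserves independence and changes the moments of the entries negligibly.

Put $\Lambda_k=\omega_k^3/\sqrt n$ and $k_0=\lfloor k_*-n^{1/3+\nu}/2\rfloor$. For $k\le k_0$ we have $\Lambda_k\gtrsim n^{3\nu/2}$.

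\begin{lemma}\label{lem-cone}
Start the recursion at a time $k'\le k_0$ from a deterministic $\xi_{k'}\in[-1/2,1/2]$. Outside an event of negligible probability, for all $k\in[k',k_0]$,
\[|\xi_k|\le|\xi_{k'}|+\Lambda_k^{-1/3},\qquad|\eta_k^+|\le1/2.\]
\end{lemma}

\begin{proof}
While $|\xi_i|\le1$ we have $\eta_i^\pm=O(n^\veps/\omega_i)$. Then \eqref{eq-rec} gives $\xi_{i+1}=\rho_i\xi_i+\chi_i$, with $|\chi_i|\lesssim n^\veps/\omega_i$ and $|\EE_i\chi_i|\lesssim n^{2\veps}/\omega_i^2$. Set $\chi_i=0$ from the first time $|\xi_i|>1$.

For $i\le k$ we have $\omega_i\ge\omega_k$ and $0\le\rho_i\le1-c\omega_k/\sqrt n$. So in $\sum_{i<k}\rho_{i+1}\cdots\rho_{k-1}\chi_i$, both the drift and the sum of the squared increment bounds are $O(n^{2\veps}/\Lambda_k)$. By Azuma's inequality, this sum exceeds $\Lambda_k^{-1/3}$ in modulus with probability at most $2\exp(-cn^{\nu/2-2\veps})$. A union bound over $k$ finishes the proof.
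\end{proof}

Let $\tau$ be the first $k$ such that $|\xi_k^j|>(\Lambda_k^j)^{-1/3}$ for some $j$ with $k\le k_-^j$. By the lemma, $\PP(\tau\le n)$ is negligible. Call $r\in\mathbb Z^p$ \emph{admissible at time $k$} if $r_j=0$ whenever $k<k_+^j$. For such $r$ define
\[H_k^r=\prod_j|y_k^j/N_k^j|^{s_j}(\xi_k^j)^{r_j},\qquad Z_k^r=\EE[H_k^r;\tau>k].\]
Note that $|H_k^r|=H_k^0$ and $Z_0^0=1$.

\subsection{The scalar and oscillatory regimes}
\begin{lemma}\label{lem-regular}
Let $[k,k')$ consist of regular steps, and let $r$ be admissible at time $k$. There are deterministic numbers $q^r=q^r_{k,k'}$, with $q^0>0$, such that
\begin{gather}
Z_{k'}^r=q^rZ_k^r+o(1)\,q^0Z_k^0+\negl,\label{eq-reg}\\
|q^r|\le q^0\exp\Big(-\frac v2\sum_jr_j^2\sum_{k\le i<k'}(\omega_i^j)^{-2}\Big).\label{eq-damp}
\end{gather}
The product $Q$ of the $q^0$ over the maximal regular intervals of $[0,n)$ satisfies
\begin{equation}\label{eq-Q}
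\log\frac Q{Q^{\mathrm G}}=\sum_js_j\bar e_n(z_j)+o(1),\qquad\log Q^{\mathrm G}=\Big(\frac v4-\frac{3v\nu}8\Big)\sum_js_j^2\log n+O(1).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: one step.} Consider a regular step $i$ on the event $\{\tau>i\}$. Write $\omega=\min_j\omega_i^j$, $\Lambda=\omega^3/\sqrt n$, $\eta^j=\eta_i^{+,j}$ and $\rho^r=\prod_j(\rho_i^j)^{r_j}$. Put
\[\epsilon_i=\omega^{-2}\big(\Lambda^{-1/3}+(i+1)^{-c_0}+n^{3\veps}/\omega\big).\]
The sum of the $\epsilon_i$ over all regular steps is $o(1)$. By \eqref{eq-rec},
\[H_{i+1}^r=\rho^rH_i^r\exp\sum_j\mathcal L_j(\log(1+\eta^j)),\qquad\mathcal L_j(\eta)=s_j\Re\eta-2\sqrt{-1}\,r_j\Im\eta.\]
Up to $O(\epsilon_i)$, the conditional expectation of the exponential is
\begin{equation}\label{eq-taylor}
1+\sum_j\EE_i\mathcal L_j\big(\eta^j-(\eta^j)^2/2\big)+\frac12\EE_i\Big(\sum_j\mathcal L_j(\eta^j)\Big)^2.
\end{equation}
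At a further cost $O(\epsilon_i)$, we make two simplifications. We set $\xi^j=0$ for the points in the scalar regime. In the quadratic terms, we replace $\eta^j$ by $A^j-B^j\xi^j$, and treat $b_{i+1}$ and $h_i$ as centered with variances $v$ and $vi$. Then \eqref{eq-taylor} becomes
\[1+\mu_i^r+\sum_{u\ne0}c_{i,u}\,\xi^u,\]
a trigonometric polynomial of degree at most two in the oscillatory $\xi^j$. All of $\mu_i^r$ and $c_{i,u}$ are $O(\omega^{-2})$. Moreover $c_{i+1,u}-c_{i,u}=O(\omega^{-4})$. Here we used $e_{i+1}-e_i=O(1/n)$, which holds whenever an oscillatory point is present.

The terms of \eqref{eq-taylor} that are linear in $r$ are purely imaginary. So, with $\langle\cdot\rangle$ denoting the average over the $\xi^j$ on the torus,
\begin{equation}\label{eq-mu}
\Re\mu_i^r=\mu_i^0-2\Big\langle\EE\Big(\sum_jr_j\Im(A^j-B^j\xi^j)\Big)^2\Big\rangle\le\mu_i^0-\sum_jr_j^2\,\EE|B^j|^2.
\end{equation}
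In the oscillatory regime $\EE|A^j|^2=\EE|B^j|^2=v/(2(\omega_i^j)^2)$.

\textbf{Step 2: there are no resonances.} We claim that $|1-\rho^u|\gtrsim\omega/\sqrt n$ whenever $c_{i,u}\ne0$. Write $\rho^j=\exp(-2\sqrt{-1}\,\theta_j)$, where $\cos\theta_j=x_j/(2\sqrt i)$ and $\sin\theta_j=\omega_i^j/\sqrt i$. Since $z_j\ne0$, both $\sin\theta_j$ and $|\sin2\theta_j|$ are $\gtrsim\omega/\sqrt n$. This settles the monomials involving one point.

If $|z_j|\ne|z_l|$, the identity $\sin(\theta_j+\theta_l)\sin(\theta_j-\theta_l)=\cos^2\theta_l-\cos^2\theta_j$ bounds both sines away from zero. If $z_l=-z_j$, then $\theta_l=\pi-\theta_j$, and only $(\xi^j\xi^l)^{\pm1}$ could be resonant. Its coefficient is a multiple of
\[\EE B^jB^l=\frac v{d^jd^l}\Big(\rho^j\rho^l+\frac i{\zeta^{+,j}\zeta^{+,l}}\Big)\]
or of the conjugate of this number. It vanishes, because $\rho^j\rho^l=1$ and $\zeta^{+,j}\zeta^{+,l}=-|\zeta^{+,j}|^2$, which is minus the index $i$.

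\textbf{Step 3: the corrector.} Let $\psi_i=\sum_{u\ne0}c_{i,u}\,\xi_i^u/(1-\rho^u)$. Its coefficients are $O(\Lambda^{-1})$, and they change by $O(\omega^{-2}\Lambda^{-1})$ in one step. Step 1 with $r+u$ in place of $r$ gives
\[\EE_i[H_{i+1}^r\xi_{i+1}^u]=\rho^{r+u}H_i^r\xi_i^u\,(1+O(\omega^{-2})).\]
Since $1+\rho^u/(1-\rho^u)=1/(1-\rho^u)$, we obtain
\[\EE_i[H_{i+1}^r(1+\psi_{i+1})]=\rho^re^{\mu_i^r}H_i^r(1+\psi_i)+O(\epsilon_i)H_i^0.\]
Define $q^r=\prod_{k\le i<k'}\rho^re^{\mu_i^r}$. Then \eqref{eq-damp} follows from \eqref{eq-mu}, on $[k,k')$ and on each of its subintervals. Take expectations and iterate, first for $r=0$ and then for general $r$. Updating the indicator of $\{\tau>i\}$ costs a negligible amount, by \eqref{eq-crude}. As $\psi_i=o(1)$ and $\sum\epsilon_i=o(1)$, this proves \eqref{eq-reg}.

\textbf{Step 4: the growth rate.} The number $\mu_i^0$ depends on the model only through the term $-e_i\sum_js_j\Re\big(1/(\zeta_i^{+,j}d_i^j)\big)$. For $i\ge1$ we have $1/(\zeta_i^+d_i)=(x/d_i-1)/(2i)$, and $x/d_i$ is imaginary in the oscillatory regime. Summing over the regular steps gives a Riemann sum for $\sum_js_j\bar e_n(z_j)$. This is the first part of \eqref{eq-Q}.

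For the second part, note that $\EE A^2=v(1+\rho)/d^2$ and $1-\rho=O(\omega_i/\sqrt n)$. Up to terms whose sum over $i$ is bounded, a point with exponent $s$ contributes to $\mu_i^0$ the amount
\[\frac{-s+vs(s-1)}{4\omega_i^2}\quad\text{if }i<k_*,\qquad\frac{s+vs+vs^2/2}{4\omega_i^2}\quad\text{if }i>k_*.\]
On each side of the window, $\sum_i\omega_i^{-2}=(2/3-\nu)\log n+O(1)$. The cross terms are $O(1/(\omega_i^j\omega_i^l))$ if $|z_j|\ne|z_l|$, and $O(|1-\rho_i^j|/(\omega_i^j)^2)$ if $z_l=-z_j$. In both cases their sum is bounded. This proves \eqref{eq-Q}.
\end{proof}

\subsection{The transition regime}
Fix a window $[k_-,k_+)$, and let $\mathcal J$ be the set of the one or two indices $j$ to which it belongs. For $j\in\mathcal J$, start the recursion at time $k_-$ from $(y,\tilde y)=(N^j_{k_-},0)$, and let $\hat Y^j$ be the resulting value of $Y^j_{k_+}$. Define
\[W=\EE\prod_{j\in\mathcal J}|\hat Y^j|^{s_j}.\]
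By \eqref{eq-crude} and Jensen's inequality, $W\lesssim n^{C\nu\vartheta_n}$. In this subsection and the next, exponents $C,c>0$ of $n$ do not depend on $\nu$, unless stated otherwise.

\begin{lemma}\label{lem-window}
If $r$ is admissible at time $k_-$, there is a deterministic $\mathsf u^r$, with $|\mathsf u^r|=1$ and $\mathsf u^0=1$, such that
\[Z_{k_+}^r=W\big(\mathsf u^rZ_{k_-}^r+o(1)Z_{k_-}^0\big)+\negl.\]
\end{lemma}

\begin{proof}
For $j\notin\mathcal J$, on $\{\tau>k_+\}$, we have $\eta_k^{+,j}=O(n^{\veps-1/2})$ during the $O(n^{1/3+\nu})$ steps of the window. So the $j$th factor of $H^r$ is multiplied by $(1+o(1))\prod_k(\rho_k^j)^{r_j}$. This defines $\mathsf u^r$.

Now let $j\in\mathcal J$. We must show that the initial value $\xi_{k_-}=O(n^{-\nu/2})$ is forgotten. Let $U$ be the matrix taking $(y,\tilde y)$ from time $k_-$ to time $k_0$, divided by $\prod_{k_-\le k<k_0}\zeta_k^+$. Since $a_k^2/k=1+O(n^{\veps-1/2})$,
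\[|\det U|=\frac{d_{k_0}}{d_{k_-}}\prod_{k_-\le k<k_0}\rho_k\frac{a_k^2}k\le e^{-2n^\nu}\]
for $n$ large. Write $U(1,\xi)^T=(y(\xi),\tilde y(\xi))^T$, which is affine in $\xi$.

By Lemma \ref{lem-cone}, outside an event of negligible probability, $y(\xi)>0$ and $|\tilde y(\xi)|\le y(\xi)$ for $\xi=\pm1/2$. By convexity the same holds for all $|\xi|\le1/2$. An affine function that is positive on $[-1/2,1/2]$ satisfies $y(\xi)/y(0)=1+O(\xi)$. Moreover,
\[U\binom1\xi=\frac{y(\xi)}{y(0)}\,U\binom10+\binom0{\xi\det U/y(0)}.\]
The last vector is $O(|\det U|/y(0))$. It is also $O(y(0))$, since the other two are. Hence it is $O(e^{-n^\nu})$.

By \eqref{eq-crude}, the rest of the window enlarges this error by at most a power of $n$ in each $L^q$. It is still negligible after being raised to the power $\min(s_j,1)\gtrsim(\log n)^{-1/2}$. Thus the $j$th factor of $H^r$ is multiplied by $(1+o(1))|\hat Y^j|^{s_j}$, up to a negligible error. The $\hat Y^j$ are independent of the past, and the lemma follows.
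\end{proof}

\begin{lemma}\label{lem-swap}
We have $|W-W^{\mathrm G}|\lesssim n^{-(c-C\nu)\vartheta_n}$, provided $\nu$ is small.
\end{lemma}

\begin{proof}
Let $\gamma=c_0/10$ and $F(Y)=\prod_{j\in\mathcal J}(|Y^j|^2+n^{-2\gamma})^{s_j/2}$. By \eqref{eq-crude} and Jensen's inequality, in both models,
\[|W-\EE F(\hat Y)|\lesssim n^{-\gamma\min_j\min(s_j,1)+C\nu\vartheta_n}.\]
The derivatives of $F$ of order at most three are $O(n^{3\gamma}(1+|Y|)^C)$.

Replace the pairs $(b_{k+1},h_k)$ in the window by their G$\beta$E counterparts, one at a time. At step $k$ write $\hat Y=U(\bar M_k+E_k)Y$. Here all matrices are block diagonal over $j\in\mathcal J$, the matrix $\bar M_k$ is $M_k$ at $b_{k+1}=h_k=0$, and $E_k$ is linear in $(b_{k+1},h_k)$. The three objects $U$, $E_k$, $Y$ are independent, and $U,Y$ satisfy the second bound in \eqref{eq-crude}.

Expand $F$ to second order in $E_k$. Between the two models, the means of $E_k$ differ by $O(n^{-2/3})$ and the second moments by $O(n^{-1/3-c_0})$. Also $\|E_k\|_q^3\lesssim n^{-1/2}$. Summing over the $O(n^{1/3+\nu})$ steps,
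\[|\EE F(\hat Y)-\EE^{\mathrm G}F(\hat Y)|\lesssim n^{3\gamma+C\nu}\big(n^{-1/3}+n^{-c_0}+n^{-1/6}\big)\lesssim n^{-c_0/2+C\nu}.\]
The lemma follows, since $\vartheta_n\le1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-univ}}
Let $\mathbf W$ be the product of the $W$ over the distinct windows. Lemmas \ref{lem-regular} and \ref{lem-window} give
\begin{equation}\label{eq-Z0}
Z_n^0=(1+o(1))\,Q\mathbf W+\negl.
\end{equation}
Now let $r\ne0$, and consider the last window belonging to an index $j$ with $r_j\ne0$. At its end $r$ is admissible and $|Z^r|\le Z^0$. The next regular interval has length of order $n$, so $q^r=o(q^0)$ on it, by \eqref{eq-damp}. Applying the two lemmas to this interval and the later ones, we get
\begin{equation}\label{eq-Zr}
Z_n^r=o(Q\mathbf W)+\negl.
\end{equation}

By \eqref{eq-phi},
\begin{equation}\label{eq-end}
\EE\prod_j|\phi_n^j/N_n^j|^{s_j}=(1+o(1))\,\EE\Big[H_n^0\prod_j\big(|1-\rho_n^j\xi_n^j|/\delta_j\big)^{s_j};\ \tau>n\Big]+\negl.
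\end{equation}
The function $k\mapsto\log|\zeta_k^+|$ has bounded total variation on $[0,n]$. Comparing its sum with its integral gives
\[\log N_n=\frac n2\log n+n(z^2/4-1/2)+O(1).\]
So by Theorem \ref{theo-gbe}, the left side of \eqref{eq-end} for the G$\beta$E is of order $n^{v\sum s_j^2/4}$. It is also $O(Z_n^0)+\negl$. Comparing with \eqref{eq-Z0} and \eqref{eq-Q}, we find that $\mathbf W^{\mathrm G}\gtrsim1$.

By Lemma \ref{lem-swap} and the upper bound on each $W$,
\[|\mathbf W-\mathbf W^{\mathrm G}|\lesssim n^{-(c-C\nu)\vartheta_n}.\]
We now fix $\nu$ so small that $C\nu<c$. Since $\vartheta_n\log n\to\infty$, this gives $\mathbf W=(1+o(1))\mathbf W^{\mathrm G}$. In particular $Q\mathbf W\gtrsim1$ in both models, and the negligible terms can be dropped.

By \eqref{eq-Z0} and \eqref{eq-Zr}, under the law weighted by $H_n^0\mathbf 1_{\tau>n}$, every nonconstant Fourier coefficient of $(\rho_n^j\xi_n^j)_j$ tends to zero. So this vector converges to the uniform law on the torus. The functions $|1-\xi|^{s_j}$ are uniformly bounded, and equicontinuous away from $\xi=1$. Hence, in both models, \eqref{eq-end} equals
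\[(1+o(1))\,Q\mathbf W\prod_j\delta_j^{-s_j}\int_0^{2\pi}|1-e^{i\theta}|^{s_j}\frac{d\theta}{2\pi}.\]
By \eqref{eq-Q}, the ratio of the two expressions is $(1+o(1))\exp\sum_js_j\bar e_n(z_j)$. Since $N_n^j$ is the same in both models, this completes the proof. \qed

\end{document}
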